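# The second moment of GL(3) L-functions twisted by Dirichlet characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a cusp form of level one on $\mathrm{GL}_3$. For every modulus $q$ we prove
$$\sum_{\chi \bmod q}\int_{-T}^{T}|L(\tfrac12+it,\pi\times\chi)|^2\,dt\ll (qT)^{17/12+\varepsilon}.$$
This breaks the large sieve exponent $3/2$ in the modulus aspect. We deduce the subconvexity exponent $3/4-1/24$ for all moduli. We also show unconditionally that Rankin–Selberg coefficients have level of distribution $12/29>2/5$.

## 1. Introduction

Let $\pi$ be a fixed cuspidal automorphic representation of $\mathrm{PGL}_3$ over $\mathbb Q$, unramified at every finite place. Examples are the Hecke–Maass cusp forms for $\mathrm{SL}_3(\mathbb Z)$ and the symmetric squares of level one eigenforms. Write $A(m,n)$ for its Fourier coefficients, and put
$$\lambda(n)=A(1,n),\qquad L(s,\pi\times\chi)=\sum_n\lambda(n)\chi(n)n^{-s}.$$
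We study
$$\mathcal M(q,T)=\sum_{\chi \bmod q}\int_{-T}^{T}|L(\tfrac12+it,\pi\times\chi)|^2\,dt .$$

The Lindelöf hypothesis predicts $\mathcal M(q,T)\ll(qT)^{1+\varepsilon}$, and the large sieve gives $(qT)^{3/2+\varepsilon}$. For $q=1$, the exponent $3/2$ was lowered to $3/2-3/88$ by Pal [Pa] and to $4/3$ by Dasgupta, Leung and Young [DLY]. To my knowledge no power saving in $q$ was known. Ganguly, Humphries, Lin and Nunes [GHLN, §1.4] single out such a saving as the input that would improve their results. We obtain one for every modulus.

**Theorem 1.** *For all integers $q\ge1$ and all real $T\ge1$,*
$$\mathcal M(q,T)\ll_{\pi,\varepsilon}(qT)^{17/12+\varepsilon}.$$

The new content is the dependence on $q$. For $q=1$ the bound of [DLY] remains stronger.

**Theorem 2.** *For every $q$, every character $\chi$ modulo $q$ and every real $t$,*
$$L(\tfrac12+it,\pi\times\chi)\ll_{\pi,\varepsilon}\big(q(1+|t|)\big)^{3/4-1/24+\varepsilon}.$$

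For prime $q$, subconvexity in $q$ is due to Munshi [Mu]. Holowinsky and Nelson [HN] obtained the saving $1/36$, and the best previous saving was Sharma's $1/32$ [Sh]. Larger savings than ours are known for self-dual $\pi$ [GHLN], for high prime powers [SZ], and for moduli with a prime factor near $q^{2/5}$ [LM]. Theorem 2 needs no such hypothesis.

**Theorem 3.** *Let $f$ be a holomorphic or Maass Hecke cusp form for $\mathrm{SL}_2(\mathbb Z)$. Uniformly for $q\le x^{12/29}$ and $(a,q)=1$,*
$$\sum_{\substack{n\le x\\ n\equiv a \bmod q}}\lambda_f(n)^2=\frac{L^{(q)}(1,\mathrm{sym}^2f)}{\zeta^{(q)}(2)}\cdot\frac xq+O_{f,\varepsilon}\big(x^{17/29+\varepsilon}\big),$$
*where the superscript $(q)$ removes the Euler factors at primes dividing $q$.*

This gives the level of distribution $12/29=2/5+2/145$. The previous levels were $2/5+1/260$ for primes, by Kowalski, Lin and Michel [KLM], and $2/5+3/305$ for high prime powers, by Zhu [Zh] (see also [LM]). For Maass forms, those results pass $2/5$ only under unproved bounds towards the Ramanujan conjecture. Theorem 3 is unconditional and holds for all moduli.

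A main step in the proof is the following estimate.

**Theorem 4.** $\displaystyle\int_0^1\Big|\sum_{n\le N}\lambda(n)e(n\alpha)\Big|^4d\alpha\ll_{\pi,\varepsilon}N^{7/3+\varepsilon}.$

Miller's pointwise bound $N^{3/4+\varepsilon}$ [Mi] together with Parseval gives only $N^{5/2+\varepsilon}$.

### Method and credits

Kowalski, Lin, Michel and Sawin [KLMS], building on [HN] and on Munshi's work, bound $\sum\lambda(n)K(n)$ for a $q$-periodic function $K$ using only the size of its Fourier transform. Their argument can be read as a statement about frequencies. Almost every $b/q$ has many approximations $a/(rl)$ with a factorable denominator, and Voronoi summation followed by Cauchy–Schwarz gains from the common factor $r$. Section 6 develops this idea for arbitrary $q$ and $T$.

For a second moment, "almost every" is not enough, because the exceptional frequencies could carry all the mass. We add two ingredients.

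1. We order the frequencies by the size of the additive twist and choose the parameters afresh for each rank. This handles all but about $(qT)^{5/6}$ frequencies.
2. We handle the remaining frequencies by Theorem 4, which follows from a new large sieve inequality for Kloosterman sums, Proposition 6(ii).

That inequality starts with duality, Poisson summation and reciprocity, as in [ALM, DLY]. It then uses the double large sieve idea of Bombieri and Iwaniec [BI]. The resulting spacing problem is solved by averaging over the dual variable.

## 2. Notation and standard facts

Throughout, $N$ is large, and all other parameters are at most a fixed power of $N$. Fix a small $\eta>0$. We write $A\preccurlyeq B$ for $A\ll N^{O(\eta)}B$, where the constant in $O(\eta)$ is absolute. Other implied constants may depend on $\pi,\eta,\varepsilon$ and on fixed smooth weights. A star restricts a sum to units, or to primitive characters.

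Fix an even Schwartz function $w\ge0$ with $w\ge1$ on $[-1,1]$ and $\widehat w$ supported in $[-1,1]$. Put
$$\mathrm{Kl}(x;c)=c^{-1/2}S(1,x;c).$$
This is real, and $\mathrm{Kl}(dn;c)=c^{-1/2}S(d,n;c)$ when $(d,c)=1$.

Besides the classical large sieve, the mean value theorem for Dirichlet polynomials and the approximate functional equation [IK], we use three facts.

**Weil's bound.** We have $|S(a,b;c)|\le\tau(c)(a,b,c)^{1/2}c^{1/2}$.

**Rankin–Selberg bounds.** Rankin–Selberg theory and the Hecke relations give
$$\sum_{n\le x}|\lambda(n)|^2\ll x,\qquad \sum_{m,n\le x}\frac{|A(n,m)|^2}{mn}\ll x^\varepsilon. \tag{1}$$

**Voronoi summation** [MS, Theorem 1.18]. For $(a,c)=1$ and $U\in C_c^\infty(0,\infty)$ with Mellin transform $\widetilde U$,
$$\sum_n\lambda(n)e\Big(\frac{an}c\Big)U\Big(\frac nN\Big)=c\sum_\pm\sum_{m\mid c}\sum_{n\ge1}\frac{A(n,m)}{mn}S\Big(\bar a,\pm n;\frac cm\Big)\Psi_\pm\Big(\frac{m^2nN}{c^3}\Big), \tag{2}$$
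where
$$\Psi_\pm(x)=\frac1{2\pi i}\int_{(\sigma)}x^{-s}G_\pm(s)\widetilde U(-s)\,ds .$$
The functions $G_\pm$ are linear combinations of the ratios $L_\infty(1+s,\tilde\pi\otimes\mathrm{sgn}^j)/L_\infty(-s,\pi\otimes\mathrm{sgn}^j)$ for $j=0,1$. They are holomorphic for $\sigma\ge-1/2$, and there $G_\pm(\sigma+it)\ll_\sigma(1+|t|)^{3\sigma+3/2}$.

## 3. Two large sieve inequalities

**Lemma 5.** *Let $(d,c)=(d',c')=1$ and $M>0$. Then*
$$\sum_{n\in\mathbb Z}w\Big(\frac nM\Big)\mathrm{Kl}(dn;c)\mathrm{Kl}(d'n;c')=\mathbf 1_{c=c'}\frac{M\widehat w(0)}c\sum_{v\bmod c}^{*}e\Big(\frac{(d-d')v}c\Big)+\frac M{\sqrt{cc'}}\sum_{k\ne0}\widehat w\Big(\frac{Mk}{cc'}\Big)Y_k,$$
*where*
$$Y_k=e\Big(-\frac{dc'}{ck}-\frac{d'c}{c'k}\Big)\sum_{\delta\mid(c,c')}\mu(\delta)\sum^*_{\substack{y\bmod k\\ (c/\delta)y\equiv c'/\delta\ (k)}}e\Big(\frac{dy+d'\bar y}k\Big). \tag{3}$$
*Moreover $Y_k=0$ unless $(c,c')\mid k$.*

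*Proof.* Open the Kloosterman sums, conjugating the second, and apply Poisson summation. This gives the first identity with
$$Y_k=\sum_{x'c-xc'=k}e\Big(\frac{d\bar x}c-\frac{d'\bar x'}{c'}\Big).$$
Here $(x,c)=(x',c')=1$, and the integer pair $(x,x')$ is taken modulo translation by the vector $(c,c')$. The term $k=0$ forces $c=c'$ and $x=x'$. The last assertion of the lemma is now clear.

Let $k\neq0$. Complete the pairs to matrices in $\mathrm{SL}_2(\mathbb Z)$:
$$\gamma=\begin{pmatrix}x&*\\c&v\end{pmatrix},\qquad\gamma'=\begin{pmatrix}x'&*\\c'&v'\end{pmatrix},\qquad\sigma=\gamma^{-1}\gamma'=\begin{pmatrix}y&*\\-k&y'\end{pmatrix}.$$
Then $yy'\equiv1\pmod k$, $c'=cy-kv$ and $c=c'y'+kv'$. Hence
$$\frac{dv}c-\frac{d'v'}{c'}=\frac{dy+d'y'}k-\frac{dc'}{ck}-\frac{d'c}{c'k}.$$

The classes $y\bmod k$ and $v\bmod c$ determine each other, and they determine the pair $(x,x')$ up to translation. Conversely, suppose that $(y,k)=1$ and that $v=(cy-c')/k$ is an integer coprime to $c$. Choose $\gamma$ with bottom row $(c,v)$ and $\sigma$ with first column $(y,-k)$. Then $\gamma'=\gamma\sigma$ produces a pair $(x,x')$.

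Finally, detect $(v,c)=1$ by Möbius inversion. The conditions $\delta\mid c$ and $\delta k\mid cy-c'$ are equivalent to those in (3). ∎

**Proposition 6.** *Let $M\geq1$, and let $(d_i,c_i)_{i\in I}$ be a finite family of coprime pairs in which each pair $(d_i\bmod c_i,\,c_i)$ occurs at most $\nu$ times. Let $\Delta$ be the least number such that*
$$\sum_{i\in I}\Big|\sum_{1\le n\le M}a_n\mathrm{Kl}(d_in;c_i)\Big|^2\le\Delta\sum_n|a_n|^2$$
*for all complex $a_n$.*

*(i) If all the $c_i$ are at most $C$ and divisible by $r$, then*
$$\Delta\preccurlyeq\nu M+|I|\,Cr^{-1/2}.$$

*(ii) If $C<c_i\le2C$ and each modulus occurs at most $\kappa$ times, then*
$$\Delta\preccurlyeq\nu M+C^{5/4}(C+M)^{1/4}(\nu|I|)^{1/4}\kappa^{1/2}.$$

Part (i) is of the type used in [HN, KLMS]. Part (ii) is the new estimate.

*Proof.* By duality, it suffices to bound
$$\sum_nw(n/M)\Big|\sum_i\beta_i\mathrm{Kl}(d_in;c_i)\Big|^2\qquad\text{when }\sum_i|\beta_i|^2=1.$$
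Apply Lemma 5. The zero frequency contributes
$$M\widehat w(0)\sum_c\frac1c\sum^*_{v\bmod c}\Big|\sum_{i:\,c_i=c}\beta_ie(d_iv/c)\Big|^2\ll\nu M,$$
as one sees by extending $v$ to all residues. Let $\mathcal O$ be the contribution of $k\ne0$.

**Proof of (i).** Fix two indices, with pairs $(d,c)$ and $(d',c')$, and put $g=(c,c')\ge r$. We may assume $k=gj$. Write $|k|=k_1k_2$ with $k_1=g\cdot(j,g^\infty)$, so that $(k_2,g)=1$.

Factor the $y$-sum in (3) by the Chinese remainder theorem. Modulo $k_2$ the congruence has at most one solution: if it is soluble, then $(c/\delta,k_2)$ divides $g$ and so equals $1$. Modulo $k_1$, if soluble, it restricts $y$ to one class modulo a divisor of $k_1$. Detect this class with additive characters. Since $(d',k_1)=1$, Weil's bound gives $Y_k\preccurlyeq k_1^{1/2}$.

Now
$$\sum_{1\le j\le J}(j,g^\infty)^{1/2}\le J\sum_{h\mid g^\infty}h^{-1/2}\preccurlyeq J.$$
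Taking $J=cc'/(gM)$, the nonzero frequencies in Lemma 5 total $\preccurlyeq(cc'/g)^{1/2}\le Cr^{-1/2}$. Since $(\sum|\beta_i|)^2\le|I|$, part (i) follows.

**Proof of (ii).** Put $K=4C^2/M$. Only $|k|\le K$ contributes, so assume $K\ge1$.

*Step 1: reduction to a bilinear phase.* With $z=cc'/C^2\in(1,4]$, the weight in Lemma 5 is $(M/C)z^{-1/2}\widehat w(4k/(Kz))$. Apart from the factor $M/C$, this function of $z$ has bounded derivatives. Mellin inversion therefore separates $c$ from $c'$ at bounded cost, multiplying the coefficients by numbers of modulus one.

The congruence in (3) forces $(c/\delta,k)=(c'/\delta,k)$. Call this number $g$, and write
$$k=gj,\qquad c_i=\delta gb_i,\qquad(b_i,j)=1,\qquad b_i\le P:=\frac{2C}{\delta g}.$$
Fix $\delta$ and $g$ with $P\ge1$, and put
$$B^2=\sum_{i:\ \delta g\mid c_i}|\beta_i|^2 .$$
Fix also $j$. For the indices $i,i'$, the congruence reads $b_iy\equiv b_{i'}\pmod j$.

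For $(b,j)=1$, let $t(b)\ge0$ be least such that $\tilde b=b+t(b)j$ is coprime to $k$. By the sieve of Eratosthenes, $t(b)\ll|k|^\varepsilon$. At a cost $\preccurlyeq1$ we may thus fix $t(b_i)=t$ and $t(b_{i'})=t'$. The admissible $y$ are then
$$y\equiv\omega\,\tilde b_{i'}\,\tilde b_i^{-1}\pmod k,$$
where $\omega$ runs over the at most $g$ units modulo $k$ with $\omega\equiv1\pmod j$. Fix $\omega$.

Let $\xi_i\in[1,|k|]$ represent $\omega\tilde b_i^{-1}\bmod k$, and put $z_i=(\xi_ib_i-1)/j\in\mathbb Z$. Modulo $1$,
$$\frac{d_iy}k-\frac{d_ic_{i'}}{c_ik}\equiv b_{i'}\theta_i+\frac{d_i\xi_it'}g,\qquad\text{where }\ \theta_i=\frac{d_iz_i}{gb_i}.$$
The last term does not depend on $i'$. The integer $z_i$ depends on $i$ only through $b_i$, and
$$jz_i\equiv-1\pmod{b_i}. \tag{4}$$

In the same way, the other half of the phase in (3) is $b_i\theta'_{i'}$ plus a function of $i'$. Here $\theta'_{i'}=d_{i'}z'_{i'}/(gb_{i'})$, where $z'_{i'}$ depends only on $b_{i'}$ and is coprime to it. We must therefore bound
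$$\Sigma=\sum_{i,i'}\beta'_i\beta''_{i'}\,e(b_{i'}\theta_i+b_i\theta'_{i'}),\qquad|\beta'_i|,|\beta''_i|\le|\beta_i|.$$

*Step 2: the double large sieve.* Put $\Phi(n,\vartheta)=\sum_i\beta_i'e(n\theta_i+b_i\vartheta)$. By Hölder's inequality,
$$|\Sigma|\le B\,|I|^{1/4}\Big(\sum_{i'}|\Phi(b_{i'},\theta'_{i'})|^4\Big)^{1/4}.$$

We claim that, among the indices with $b_{i'}=n$, an arc of length $1/P$ contains at most $2\nu\delta g$ of the points $\theta'_{i'}$. Indeed, $h=(z'_{i'},gn)$ divides $g$. The map $d\mapsto dz'_{i'}/(gn)$ from $\mathbb Z/\delta gn\mathbb Z$ to $\mathbb R/\mathbb Z$ has fibres of size $\delta h$, and its image has spacing $h/(gn)$. Since $n\le P$, the arc contains at most $2g/h$ image points. This proves the claim.

Apply the large sieve to the trigonometric polynomial $\Phi(n,\cdot)^2$ and sum over $n\le P$:
$$\sum_{i'}|\Phi(b_{i'},\theta'_{i'})|^4\ll\nu\delta gP\sum_{n\in\mathbb Z}w(n/P)\int_0^1|\Phi(n,\vartheta)|^4d\vartheta .$$
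Expand the fourth power, abbreviating the indices $i_1,\dots,i_4$ to $1,\dots,4$. The integral forces
$$b_1+b_2=b_3+b_4. \tag{5}$$
The $n$-sum is $O(P)$, and it vanishes unless $\|\theta_1+\theta_2-\theta_3-\theta_4\|\le1/P$. Multiplying by $g$ and using (4), this condition implies
$$\Big\|\frac{d_1\bar j}{b_1}+\frac{d_2\bar j}{b_2}-\frac{d_3\bar j}{b_3}-\frac{d_4\bar j}{b_4}\Big\|\le\frac gP, \tag{6}$$
where each inverse is taken modulo its own denominator.

Let $E_j$ be the sum of $|\beta_1\beta_2|^2$ over all quadruples with $\delta g\mid c_i$ and $(b_i,j)=1$ that satisfy (5) and (6). By symmetry and the inequality $2|\beta_1\beta_2\beta_3\beta_4|\le|\beta_1\beta_2|^2+|\beta_3\beta_4|^2$,
$$\Sigma\ll B\,\big(|I|\,\nu\delta gP^2E_j\big)^{1/4}. \tag{7}$$

*Step 3: the spacing problem on average.* We show that
$$\sum_{0<|j|\le K/g}E_j\preccurlyeq\kappa^2(C+K)B^4. \tag{8}$$
Fix $i_1,i_2$. For $i_3,i_4$ satisfying (5), put
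$$D=b_1b_2b_3b_4,\qquad D_0=D\Big(\frac{d_1}{b_1}+\frac{d_2}{b_2}-\frac{d_3}{b_3}-\frac{d_4}{b_4}\Big)\in\mathbb Z.$$

Suppose first that $D\nmid D_0$. If (6) holds, the expression inside it is congruent modulo $1$ to $s/D$ for an integer $s$ with $|s|\le gD/P$. Multiplying by $j$ gives
$$js\equiv D_0\pmod D,\qquad|js|\le KD/P.$$
So $js$ is one of $O(1+K/P)$ nonzero integers. By the divisor bound there are $\preccurlyeq1+K/P$ possible $j$. At most $P\kappa^2$ pairs $(i_3,i_4)$ satisfy (5). This case therefore gives $\preccurlyeq\kappa^2(P+K)$ triples $(i_3,i_4,j)$.

Suppose next that $D\mid D_0$. Reducing modulo $b_3$ and using $(d_3,b_3)=1$, we get $b_3\mid b_1b_2b_4$. By (5), this means $b_3\mid b_1b_2(b_1+b_2)$. So there are $\preccurlyeq1$ choices of $(b_3,b_4)$, and $\preccurlyeq\kappa^2K$ triples $(i_3,i_4,j)$.

Summing over $i_1,i_2$ with weight $|\beta_1\beta_2|^2$ proves (8).

*Step 4: conclusion.* Sum (7) over the at most $g$ values of $\omega$, and over $j$ using Hölder's inequality and (8). Since $\delta g^2P^2\le4C^2$, the total is
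$$\preccurlyeq g\Big(\frac Kg\Big)^{3/4}\big(|I|\nu\delta gP^2\kappa^2(C+K)\big)^{1/4}B^2\ll K^{3/4}\big(|I|\nu\kappa^2C^2(C+K)\big)^{1/4}B^2 .$$
By the divisor bound, $\sum_{\delta,g}B^2\preccurlyeq1$. Restoring the factor $M/C=4C/K$ gives
$$\mathcal O\preccurlyeq C^{3/2}(1+C/K)^{1/4}(\nu|I|)^{1/4}\kappa^{1/2}.$$
As $C/K=M/(4C)$, this proves (ii). ∎

## 4. Additive twists near rational points

Fix a smooth function $V$ supported in $[1,2]$, and put
$$F(\alpha)=N^{-1/2}\sum_n\lambda(n)V(n/N)e(n\alpha).$$
For a reduced fraction $a/c$ modulo $1$ and parameters $Z\ge1$ and $M>0$, define
$$\mathcal D_{Z,M}\Big(\frac ac\Big)=N^{-100}+\sum_\pm\sum_{m\mid c}\frac1m\int_{|t|\le ZN^\eta}\Big|\sum_{n\le M/m^2}\frac{A(n,m)}{n^{1/2+it}}\mathrm{Kl}\Big(\pm\bar an;\frac cm\Big)\Big|^2dt .$$

**Lemma 7.** *If $M\ge N^{\eta-1}(cZ)^3$, then*
$$\sup_{|\xi|\le Z}\Big|F\Big(\frac ac+\frac\xi N\Big)\Big|^2+\int_{-Z}^Z\Big|F\Big(\frac ac+\frac\xi N\Big)\Big|^2d\xi\preccurlyeq\mathcal D_{Z,M}\Big(\frac ac\Big).$$

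*Proof.* Let $U$ be smooth and supported in $[1,2]$, with $\|U^{(j)}\|_2\ll_jZ^j$ for all $j\ge0$. Then $\widetilde U(\sigma+it)\ll_{\sigma,j}(1+|t|/Z)^{-j}$. For large $\sigma$ this gives $\Psi_\pm(x)\ll_\sigma Z^{5/2}(Z^3/x)^\sigma$. The terms of (2) with $m^2n>M$ are therefore negligible.

In the remaining terms take $\sigma=-1/2$, where $G_\pm\ll1$, and truncate the integral at $|t|\le ZN^\eta$. We obtain
$$N^{-1/2}\Big|\sum_n\lambda(n)e\Big(\frac{an}c\Big)U\Big(\frac nN\Big)\Big|\ll N^{-50}+\sum_\pm\sum_{m\mid c}\frac1{\sqrt m}\int_{|t|\le ZN^\eta}|\widetilde U(\tfrac12-it)|\,\Big|\sum_{n\le M/m^2}\frac{A(n,m)}{n^{1/2+it}}\mathrm{Kl}\Big(\pm\bar an;\frac cm\Big)\Big|\,dt.$$
By Plancherel, $\int|\widetilde U(\frac12-it)|^2dt\ll1$. By Cauchy–Schwarz, the square of the left side is thus $\preccurlyeq\mathcal D_{Z,M}(a/c)$.

Taking $U(x)=V(x)e(\xi x)$ bounds the supremum. Taking $U(x)=V(x)\int_{-Z}^Z\phi(\xi)e(\xi x)\,d\xi$ with $\|\phi\|_2=1$ bounds the integral, by duality. ∎

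**Lemma 8.** *Let $\mathcal F$ be a set of distinct reduced fractions modulo $1$, and let $S=\sum_{\mathcal F}\mathcal D_{Z,M}$.*

*(a) If all denominators equal $c$, then $S\preccurlyeq cZ+M$.*

*(b) If all denominators are at most $C$ and divisible by $r$, then $S\preccurlyeq Z(M+|\mathcal F|Cr^{-1/2})$.*

*(c) If all denominators lie in $(C,2C]$ and each occurs at most $\kappa$ times, then*
$$S\preccurlyeq Z\big(M+C^{5/4}(C+M)^{1/4}|\mathcal F|^{1/4}\kappa^{1/2}\big).$$

*Proof.* Fix the sign and $m$, and put $a_n=A(n,m)n^{-1/2}$ for $n\le M/m^2$. Each pair $(\pm\bar a\bmod c/m,\ c/m)$ arises from at most $m$ fractions.

For (a), put $c'=c/m$. Opening the Kloosterman sums and using Parseval twice,
$$\frac1m\sum^*_{a\bmod c}\Big|\sum_na_nn^{-it}\mathrm{Kl}(\pm\bar an;c')\Big|^2\le c'\sum_{y\bmod c'}\Big|\sum_{n\equiv y\ (c')}a_nn^{-it}\Big|^2.$$
In each class, the numbers $\log n$ are spaced by at least $c'm^2/M$. By the mean value theorem, the integral over $t$ is
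$$\ll\Big(c'ZN^\eta+\frac M{m^2}\Big)\sum|a_n|^2\preccurlyeq\frac{cZ+M}m\sum|a_n|^2.$$
Now sum over $m$ using (1).

For (b) and (c), fix $t$ as well, and apply Proposition 6 with $\nu=m$, length $M/m^2$ and moduli $c/m$. In case (b) these moduli are divisible by $r/(r,m)\ge r/m$. In both cases the resulting bound for $\Delta$ is no larger than the bound for $m=1$. Integrate over $t$ and sum over $m$ using (1). ∎

## 5. The fourth moment

**Proposition 9.** $\displaystyle N\int_0^1|F(\alpha)|^4d\alpha\preccurlyeq N^{4/3}.$

*Proof.* Put $Q=N^{1/2}$. By Dirichlet's theorem, every $\alpha$ lies within $1/(cQ)$ of a reduced fraction $a/c$ with $c\le Q$. Consider one dyadic range $C<c\le2C$ with $\frac12\le C\le Q$. Put
$$Z=Q/C,\qquad M=8N^\eta Q,\qquad\mathcal D=\mathcal D_{Z,M}.$$
Then $1/(cQ)\le Z/N$. By Lemma 7, it suffices to show that $\sum\mathcal D(a/c)^2\preccurlyeq N^{4/3}$, summed over this range.

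We claim that every set $\mathcal F$ of such fractions satisfies
$$S:=\sum_{\mathcal F}\mathcal D\preccurlyeq Q^{4/3}|\mathcal F|^{1/2}. \tag{9}$$
After splitting $\mathcal F$ into $O(\log N)$ parts, we may assume that each denominator present occurs between $\kappa/2$ and $\kappa$ times, with $\kappa\geq1$. There are then at most $2\min(C,|\mathcal F|/\kappa)$ denominators. Parts (a) and (c) of Lemma 8 give
$$S\preccurlyeq QC,\qquad S\preccurlyeq Q|\mathcal F|/\kappa,\qquad S\preccurlyeq QZ+Q^{3/2}|\mathcal F|^{1/4}\kappa^{1/2}.$$

Since $\min(C,Z)\le Q^{1/2}$, the first and third bounds imply $S\preccurlyeq Q^{3/2}|\mathcal F|^{1/4}\kappa^{1/2}$. Square this and multiply by the second bound. The result is $S^3\preccurlyeq Q^4|\mathcal F|^{3/2}$, which is (9).

By (9), the $n$-th largest value of $\mathcal D$ is $\preccurlyeq N^{2/3}n^{-1/2}$. Squaring and summing over $n$ completes the proof. ∎

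*Proof of Theorem 4.* Decompose the sum into $O(\log N)$ smooth pieces by a partition of unity, and apply Proposition 9 to each. The cutoff $n\le N$ is convolution with a Dirichlet kernel, which has $L^1$ norm $O(\log N)$. It therefore costs $O(\log N)$ in $L^4$. ∎

## 6. The mean square near fractions with denominator q

In this section $X=qT$ and $X^{4/3}\le N\le X^2$. Let $\mathfrak M\subset\mathbb R/\mathbb Z$ consist of the points
$$\alpha(b,u)=\frac bq+\frac T{Nu},\qquad b\in(\mathbb Z/q\mathbb Z)^\times,\quad1\le u\le2.$$
This is a union of $\varphi(q)$ disjoint arcs. Divide each arc into $\lfloor T\rfloor$ equal intervals, called *cells*. There are at most $X$ cells. Each has length between $1/(2N)$ and $1/N$, and corresponds to a $u$-interval of length at least $1/(2T)$.

Given $W$ with $N^\eta\le W\le X^{1/6}$, put
$$H=X(W/N)^{1/2},\qquad L=WN^{1/2}X^{-2/3},\qquad R=X^{2/3}W^{-1/2}.$$
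Then $H,R\ge1$ and $L\ge N^\eta$, and
$$RL=(NW)^{1/2}=HN/X,\qquad RHL=XW,\qquad XL^2\le N. \tag{10}$$

A *representation* of $\alpha$ is a triple of integers $(r,l,a\bmod rl)$ such that
$$R/4\le r\le5R,\qquad L<l\le2L,\qquad\Big\|\alpha-\frac a{rl}\Big\|\le\frac1N.$$
The next lemma is our form of the amplification step of [KLMS].

**Lemma 10.** *All but $O(N^\varepsilon X/W)$ cells contain a point with $\gg W/\log N$ representations.*

*Proof.* Let $\mathcal L$ be the set of primes in $(L,2L]$ not dividing $q$, so that $|\mathcal L|\gg L/\log N$. Fix a nonzero smooth function $w_0$ with values in $[0,1]$ and support in $[-\frac14,\frac14]$. Define
$$\varrho(b,u)=\sum_{H<h\le2H}\ \sum_{l\in\mathcal L}\ \sum_{r\equiv-h\overline{bl}\ (q)}w_0\Big(\frac{r-r_0}{R/T}\Big),\qquad r_0=\frac{hNu}{Xl}\in[R/2,4R].$$

For a nonzero term we have $R/4\le r\le5R$, and $a=(brl+h)/q$ is an integer. Moreover
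$$\Big|\frac a{rl}-\alpha(b,u)\Big|=\frac T{Nu}\cdot\frac{|r_0-r|}r\le\frac1N.$$
Distinct terms give distinct triples, because $0<h/(qrl)<1$. So $\alpha(b,u)$ has at least $\varrho(b,u)$ representations.

Poisson summation in $r$ gives
$$\varrho(b,u)=\frac RX\sum_{h,l}\sum_{j\in\mathbb Z}\widehat w_0\Big(\frac{jR}X\Big)e\Big(-\frac{jh\overline{bl}}q-\frac{jhNu}{qXl}\Big).$$
By (10), the terms with $j=0$ contribute a constant $\varrho_0\gg W/\log N$.

To bound the variance, extend $\bar b$ to all residues modulo $q$, and majorize the interval $1\le u\le2$ by the weight $w(u-1)$. Expand the square, with variables $j,h,l$ and $j',h',l'$, where $jj'\ne0$. The sum over $\bar b$ forces
$$jhl'-j'h'l=qk\qquad\text{for some }k\in\mathbb Z.$$
The integral over $u$ then vanishes unless $N|k|\le Xll'$. By (10), this forces $|k|\le4$.

Given $j,h,l',k$, the nonzero product $j'h'l$ is determined. This leaves $O((N|j|)^\varepsilon)$ choices of $j',h',l$. Hence
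$$\sum^*_{b\bmod q}\int_1^2|\varrho(b,u)-\varrho_0|^2du\ll N^\varepsilon\Big(\frac RX\Big)^2q\cdot\frac XR\cdot HL=N^\varepsilon qW.$$
A cell on which $\varrho<\varrho_0/2$ everywhere contributes at least $\varrho_0^2/(8T)$ to the left side. There are therefore $O(N^\varepsilon X/W)$ such cells. ∎

**Proposition 11.** $\displaystyle N\int_{\mathfrak M}|F(\alpha)|^2d\alpha\preccurlyeq N^{1/2}X^{2/3}+N^{2/3}X^{5/12}.$

*Proof.* Order the cells so that the suprema of $|F|$ on them satisfy $F_1\ge F_2\ge\cdots$. Put $n_0=N^\eta X^{5/6}$. By Cauchy–Schwarz and Proposition 9, the cells of rank at most $n_0$ contribute
$$\preccurlyeq n_0^{1/2}N^{2/3}\preccurlyeq N^{2/3}X^{5/12}.$$
The other cells contribute at most $\sum_{n>n_0}F_n^2$. It therefore suffices to prove
$$nF_n^2\preccurlyeq N^{1/2}X^{2/3}\qquad(n>n_0). \tag{11}$$

Fix such a rank $n$ and choose $W=N^\eta X/n$, which lies in $[N^\eta,X^{1/6}]$. Apply Lemma 10 with $\varepsilon=\eta/2$. For large $N$, at least half of the first $n$ cells contain a point with $\gg W/\log N$ representations.

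Choose one such point in each of these cells, and let $\mathcal S$ be the set of all their representations. If $(r,l,a)$ represents a point of a cell, the whole cell lies within $2/N$ of $a/(rl)$. Each triple thus arises from $O(1)$ cells, and so
$$|\mathcal S|\gg nW/\log N. \tag{12}$$

Partition $\mathcal S$ into sets $\mathcal S_{r,g}$ according to $r$ and $g=(a,rl)$. Within $\mathcal S_{r,g}$ the fractions $a/(rl)$ are distinct, since the reduced denominator $rl/g$ determines $l$. These denominators are at most $10RL/g$, and they are divisible by $r/(r,g)\ge r/g$.

Put $M_g=N^{\eta-1}(20RL/g)^3$. By Lemma 7, every triple in $\mathcal S_{r,g}$ satisfies $F_n^2\preccurlyeq\mathcal D_{2,M_g}(a/(rl))$, with the fraction taken in lowest terms. Lemma 8(b) now gives
$$|\mathcal S|F_n^2\preccurlyeq\sum_{r,g}\Big(\frac{(RL)^3}{Ng^3}+|\mathcal S_{r,g}|R^{1/2}L\Big)\ll\frac{R(RL)^3}N+|\mathcal S|R^{1/2}L.$$
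By (12) and the definitions of $R$ and $L$,
$$nF_n^2\preccurlyeq\frac{R(RL)^3}{NW}+\frac XWR^{1/2}L=N^{1/2}X^{2/3}\big(1+W^{-1/4}\big).$$
This proves (11). ∎

## 7. Proofs of Theorems 1 and 2

Let $X=qT$ and $N\le X^{3/2}$. We first prove
$$\sum^*_{b\bmod q}\int_{-T}^T\Big|F\Big(\frac bq+\frac\xi N\Big)\Big|^2d\xi\ll X^{17/12+\varepsilon}. \tag{13}$$
The arcs involved cover each point $O(1+X/N)$ times. So the left side is $O(X+N)$, by Parseval and (1). We may therefore assume $N>X^{17/12}$.

Consider the range $T'/2\le\xi\le T'$ with $1\le T'\le T$, and put $X'=qT'$. If $N\le X'^2$, Proposition 11 applies with $X'$ in place of $X$. It bounds the contribution of this range by
$$\preccurlyeq N^{1/2}X^{2/3}+N^{2/3}X^{5/12}\ll X^{17/12}.$$
If $N>X'^2$, Cauchy–Schwarz and Proposition 9 bound it by $\preccurlyeq X'^{1/2}N^{2/3}\le N^{11/12}\le X^{11/8}$.

Negative $\xi$ are handled by complex conjugation, which replaces $\pi$ by $\tilde\pi$ and $V$ by $\overline V$. The range $|\xi|\le1$ is covered by four translates of $[\frac12,1]$, and translation by $\xi_0$ only replaces $V(x)$ by $V(x)e(\xi_0x)$. Taking $\eta$ small proves (13).

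Next we pass to Dirichlet polynomials. For any sequence $(a_n)$ supported in $[N,2N]$,
$$\int_{-T}^T\Big|\sum_na_nn^{-it}\Big|^2dt\ll\int_{\mathbb R}\Big|\sum_na_ne(n\xi/N)\Big|^2\frac{d\xi}{1+\xi^2/T^2}. \tag{14}$$
To see this, let $\|\phi\|_2=1$ and put $U(x)=V_1(x)\int_{-T}^T\phi(t)x^{-it}dt$, where $V_1\in C_c^\infty(0,\infty)$ equals $1$ on $[1,2]$. Plancherel gives $\|U\|_2\ll1$ and $\|U'\|_2\ll T$, so $\int|\widehat U(\xi)|^2(1+\xi^2/T^2)\,d\xi\ll1$. Since
$$\sum_na_nU(n/N)=\int\widehat U(\xi)\sum_na_ne(n\xi/N)\,d\xi,$$
Cauchy–Schwarz and duality give (14).

Gauss sums give the usual inequality
$$\sum^*_{\chi\bmod q}\Big|\sum_nc_n\chi(n)\Big|^2\le\sum^*_{b\bmod q}\Big|\sum_nc_ne(bn/q)\Big|^2.$$
Put $P_N(t,\chi)=N^{-1/2}\sum_n\lambda(n)\chi(n)n^{-it}V(n/N)$. Combine the last inequality with (14), and apply (13) with $2^jT$ in place of $T$ for each $j\ge0$. The sum over $j$ converges because $17/12<2$. We obtain
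$$\sum^*_{\chi\bmod q}\int_{-T}^T|P_N(t,\chi)|^2dt\ll(qT)^{17/12+\varepsilon}\qquad\big(N\le(qT)^{3/2}\big). \tag{15}$$

For primitive $\chi$, the function $L(s,\pi\times\chi)$ is entire and has conductor $q^3$. Apply the approximate functional equation [IK, Theorem 5.3], insert a smooth partition of unity, and write the weight as a Mellin integral on the line $\Re u=\varepsilon$. The dual Dirichlet polynomials are complex conjugates of polynomials of the same form. For $|t|\le T$ this gives the standard inequality
$$|L(\tfrac12+it,\pi\times\chi)|^2\ll X^{O(\varepsilon)}\Big(1+\sum_N\int_{|v|\le X^\varepsilon}|P_N(t+v,\chi)|^2dv\Big). \tag{16}$$
Here $N\le X^{3/2+\varepsilon}$ runs over $O(\log2X)$ values, and $V$ depends only on $\varepsilon$.

Apply (15) with $2TX^\varepsilon$ in place of $T$. Summing and integrating (16) proves Theorem 1 for primitive characters. Using (16) for a single pair $(t,\chi)$, with $T=1+|t|$, proves Theorem 2 for primitive characters.

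On the critical line, passing from a primitive character to an induced character modulo $q$ multiplies the $L$-value by $O(q^\varepsilon)$. Summing over the conductors dividing $q$ completes both proofs. ∎

## 8. Proof of Theorem 3

Take $\pi=\mathrm{sym}^2f$, which is cuspidal because $f$ has level one. Then
$$\lambda_f(n)^2=\sum_{d^2lm=n}\mu(d)\lambda(m).$$
Put $T=2x^{12/29}/q\ge2$.

Since $\lambda_f(n)^2\ge0$, we may bound the sharp cutoff above and below by smooth weights $U(n/x)$. Choose them equal to $1$ on $[0,1-1/T]$ and to $0$ beyond $1+1/T$, with $U^{(j)}\ll_jT^j$. Then $\widetilde U(1)=1+O(1/T)$, and
$$\widetilde U(s)\ll_j|s|^{-1}(1+|s|/T)^{-j}\qquad(\tfrac12\le\Re s\le2).$$
The smoothed sum equals
$$\frac1{\varphi(q)}\sum_{\chi\bmod q}\frac{\bar\chi(a)}{2\pi i}\int_{(2)}L(s,\chi)L(s,\pi\times\chi)\Big(\sum_{d\le2x}\frac{\mu(d)\chi(d^2)}{d^{2s}}\Big)\widetilde U(s)x^s\,ds.$$

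Move the contour to $\Re s=\frac12$. The only pole is at $s=1$, for the principal character. It gives the stated main term, with an error $O(x^{1+\varepsilon}/(qT))$.

On the new line the $d$-sum is $O(\log x)$. We use Cauchy–Schwarz, Theorem 1, and the classical bound
$$\sum_{\chi\bmod q}\int_{-Y}^Y|L(\tfrac12+it,\chi)|^2dt\ll(qY)^{1+\varepsilon}.$$
Summing over $Y=1,2,4,\dots$, the integrals contribute
$$\ll x^{1/2+\varepsilon}\sum_Y(qY)^{-1+\frac12+\frac{17}{24}+\varepsilon}(1+Y/T)^{-1}\ll x^{1/2+\varepsilon}(qT)^{5/24}.$$
Since $qT=2x^{12/29}$, both error terms are $O(x^{17/29+\varepsilon})$. ∎
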